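# A short proof of the exhaustion theorem for tame supercuspidal representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a nonarchimedean local field of odd residual characteristic, all of whose maximal tori are tame. We give a short proof that every irreducible supercuspidal representation of $G$ arises from Yu's construction. This contains the exhaustion theorems of Kim and of Fintzen. The proof rests on one formula comparing eigenspaces at nearby points of a building.

## 1. Introduction

Let $k$ be a nonarchimedean local field of residual characteristic $p$, and let $G$ be a connected reductive $k$-group. Representations are smooth and complex. Yu [Yu], generalizing Adler [Ad], constructed irreducible supercuspidal representations of $G(k)$ by compact induction. There are two general exhaustion theorems for this construction.

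* Kim [Ki, Theorem 19.1] proved exhaustion for $\operatorname{char}k=0$ under four hypotheses (H$k$), (HB), (HGT) and (H$\mathcal N$). Her proof matches the Plancherel formulas of the group and its Lie algebra, using asymptotic character expansions. It then analyzes Hecke algebras and Jacquet modules.
* Fintzen [Fi1, Theorem 8.1] proved exhaustion in any characteristic, provided that $G$ splits over a tame extension and $p$ does not divide the order of the absolute Weyl group. This is the strongest earlier result, and the simplest earlier proof, that I know. She finds generic elements by invariant theory and recursively builds an auxiliary datum on a sequence of derived groups. She then converts this datum into a type of Kim and Yu [KY]. Her paper also gives types for all Bernstein blocks, which we do not discuss.

**Theorem.** *Suppose that $p\neq2$ and that*

(T) *every maximal $k$-torus of $G$ splits over a tamely ramified extension.*

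*Then every irreducible supercuspidal representation of $G(k)$ arises from Yu's construction. In particular, it is compactly induced from an open subgroup that is compact modulo the centre.*

This contains Kim's theorem. Condition (T) is the first half of (HGT). Hypothesis (HB) excludes $p=2$ unless $G$ is a form of $\mathrm{GL}_n$. In that case (H$k$) excludes it, because for $p=2$ the exponential diverges on central elements of valuation in $(0,1]$. Fintzen's hypotheses also imply ours, except in the trivial case of a torus. Ours allow in addition some primes dividing the order of the Weyl group, for certain inner forms of types $A_n$, $D_n$ and $E_6$ [Fi2, Theorem 2.4].

**What is new.** The main contribution is the proof. Take a representation $V$ and an unfinished Yu datum with smallest group $H$. To each point $y$ of the building of $H$ and each depth $t$ we attach an eigenspace $V_y(t)\subset V$. We factor out Yu's Heisenberg–Weil representation $\kappa_y$ at every stage of the induction, rather than once at the end. If $W_y$ is its multiplicity space, then for $z$ near $y$ we obtain

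$$V_z(t)=\kappa_y^+\otimes W_y^{H_{z,t+}},\qquad \kappa_y^+\neq0 .$$

So these spaces behave locally like the Moy–Prasad fixed spaces of a single representation of $H$. This formula drives both halves of the proof.

* For $t>0$ it lets us refine the datum and lower $t$ (§5).
* For $t=0$ it shows that, in a supercuspidal representation, the points with $V_y(0)\ne0$ are isolated modulo the centre. This gives Yu's three remaining conditions (anisotropy, vertex, cuspidality) at once (§6).

We need no Plancherel formula, exponential map, invariant theory, auxiliary datum, Hecke algebra or theory of covers. We do not assume the existence of minimal $K$-types or the depth-zero case of the theorem. No result of [Ki] or [Fi1] is used.

**Borrowed ideas.** Successive refinement of a minimal $K$-type is the strategy of [HM], [BK] and [Fi1]. Averaging along a ray comes from [MP, 6.7] and also appears in [Ki, §17]. The argument for Lemma 2(b) is from [Fi3, §3], and related comparisons between nearby points are used for $t=0$ in [KY] and [DF]. Lemma 4 is a version of the existence of good cosets in [AR], [KM] and [Fi1, §3]. Lemma 5 is a standard approximation argument (compare [Yu, §§8–9]). All three lemmas are proved below.

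## 2. Background

We write $H$ both for a $k$-group and for its group of $k$-points, and $\mathfrak h$ for its Lie algebra. We extend the normalized valuation $\operatorname{val}$ of $k$ to $\bar k$. Fix an additive character $\psi$ of $k$ that is nontrivial on the integers and trivial on their maximal ideal. For a root $\alpha$, put $h_\alpha=d\alpha^\vee(1)$. For a compact group $Q$, let $e_Q$ denote averaging over $Q$. From now on $p\ne2$ and (T) holds.

### 2.1. The prime $p$

**Lemma 1.** *Let $T$ be a maximal torus of $G$, and let $\Psi$ be any subset of the absolute root system $\Phi(G,T)$. Then $X^*(T)/\mathbb Z\Psi$ and $X_*(T)/\mathbb Z\Psi^\vee$ have no $p$-torsion.*

*Proof.* The adjoint group of $G$ is a product of Weil restrictions of absolutely simple groups, and each of these satisfies (T). By [Fi2, Theorem 2.4], each factor falls into one of the following cases: $p$ does not divide the order of its Weyl group; its type is $A_n$ and $p\nmid n+1$; its type is $D_p$ with $p\geq5$; its type is $E_6$ and $p=5$.

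In every case $p$ is good for $\Phi=\Phi(G,T)$ and for $\Phi^\vee$, and is prime to the index of connection. Goodness says that $\mathbb Z\Phi/\mathbb Z\Psi$ has no $p$-torsion [SS, I.4]. The torsion of $X^*(T)/\mathbb Z\Phi$ has order dividing the index of connection. This proves the first claim, and the second is dual. ∎

### 2.2. Filtrations

We use the following standard facts ([BT], [Ad, §1], [Yu, §§1–2]). Here $H'\subset H$ are twisted Levi subgroups of $G$, possibly maximal tori, and $E/k$ is a tame Galois extension splitting the tori under discussion.

**(B1)** The extended building $\mathcal B(H)$ is the set of Galois-fixed points of $\mathcal B(H,E)$. We regard $\mathcal B(H')$ as a convex subset of $\mathcal B(H)$. For every maximal $k$-torus $T\subset H$, the apartment $\mathcal A(T,E)$ meets $\mathcal B(H)$. Every apartment $\mathcal A(S)$ of $\mathcal B(H)$ lies in $\mathcal A(T,E)$ for some maximal $k$-torus $T\supset S$.

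**(B2)** The filtrations $\mathfrak h_{x,a}$, $\mathfrak h^*_{x,a}$ and, in positive depth, $H_{x,a}$ are obtained from those over $E$ by taking $k$-points. We have $X\in\mathfrak h^*_{x,a}$ if and only if
$$\operatorname{val}X(Y)\ge a+b\quad\text{for all } b\in\mathbb R \text{ and } Y\in\mathfrak h(E)_{x,b}.$$
Write $\mathfrak h=\mathfrak h'\oplus\mathfrak h'^\perp$, where $\mathfrak h'^\perp$ comes from the root spaces outside $\mathfrak h'$. This splitting respects the filtrations at points of $\mathcal B(H')$. We embed $\mathfrak h'^*$ in $\mathfrak h^*$ by extension by zero.

For $x\in\mathcal B(H')$ and $a\ge b\ge a/2>0$, let $(H',H)_{x,a,b}$ be Yu's group with depth $a$ on $H'$ and depth $b$ on the remaining root groups of $H$. Indices of the form $r+$ are allowed.

**(B3)** For real $b>0$ there is the Moy–Prasad isomorphism $H_{x,b}/H_{x,b+}\cong\mathfrak h_{x,b}/\mathfrak h_{x,b+}$. Under these isomorphisms, commutators induce Lie brackets. They are defined over $E$ on the torus and on each root group separately. They are therefore compatible with twisted Levi subgroups, with $H\to H/H_{\rm der}$, and with moving $x$ in an apartment. For $a>b$ they identify $(H',H)_{x,a,b}/(H',H)_{x,a,b+}$ with $\mathfrak h'^\perp_{x,b}/\mathfrak h'^\perp_{x,b+}$.

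The map $X\mapsto\psi_X:=\psi\circ X$ identifies $\mathfrak h^*_{x,-b}/\mathfrak h^*_{x,(-b)+}$ with the character group of $H_{x,b}/H_{x,b+}$.

**(B4)** Let $S$ be a maximal split torus of $H'$, let $y\in\mathcal A(S)$, and let $\lambda\in X_*(S)\otimes\mathbb R$. Let $MU^+$ and $MU^-$ be the opposite parabolic subgroups of $G$ defined by $\lambda$. Each positive-depth group above is the product of its intersections with $U^-$, $M$ and $U^+$.

Put $z=y+\epsilon\lambda$. For a fixed real $c$ and small $\epsilon>0$, an affine root $f$ satisfies $f(z)>c$ exactly when either $f(y)>c$, or $f(y)=c$ and $f$ increases along $\lambda$. Hence, for fixed real $a,b$ as above, $t\geq0$, and small $\epsilon$,
$$
\begin{aligned}
(H',H)_{z,a+,b+}&=(H',H)_{y,a+,b+}\,\big((H',H)_{y,a,b}\cap U^+\big),\\
H'_{z,t+}&=H'_{y,t+}\,(H'_{y,t}\cap U^+),\qquad H'_{z,t}\subset H'_{y,t}.
\end{aligned}\tag{1}
$$
Every smooth character of $H$ is trivial on $H\cap U^\pm$, since each element of these groups has $S$-conjugates tending to $1$.

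### 2.3. Yu's construction

Let $H'\subsetneq H$. A character $\phi$ of $H'$ is *$H$-generic of depth $r$* at $x$ if $\phi=\psi_\Gamma$ on $H'_{x,r}$ for some $H'$-invariant $\Gamma\in\mathfrak h'^*_{x,-r}$ such that
$$\operatorname{val}\Gamma(h_\alpha)=-r\quad\text{for all roots $\alpha$ of $H$ that are not roots of $H'$.}$$
This is Yu's condition GE1. His second condition GE2 follows from GE1 when $p$ is not a torsion prime for the dual root datum of $H$ [Yu, Lemma 8.1]. By Lemma 1, this is always the case here.

A **chain** $\Sigma$ consists of twisted Levi subgroups $H=G^0\subsetneq\dots\subsetneq G^d=G$ with $d\geq0$, numbers $0<r_0<\dots<r_d\le\infty$, and characters $\phi_i$ of $G^i$, subject to two conditions.

* For $i<d$, the character $\phi_i$ is $G^{i+1}$-generic of depth $r_i$ at every point of $\mathcal B(G^i)$.
* Either $\phi_d$ has depth $r_d$ at every point of $\mathcal B(G)$, or $\phi_d=1$ and $r_d=\infty$. (In the latter case Yu writes $r_d=r_{d-1}$, with $r_{-1}=0$.)

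Put $\theta_i=\phi_i\phi_{i+1}\cdots\phi_d|_{G^i}$. For $y\in\mathcal B(H)$ and $1\le i\le d$, write $r=r_{i-1}$ and define
$$J^i_y=(G^{i-1},G^i)_{y,r,\frac r2},\qquad J^i_{y,+}=(G^{i-1},G^i)_{y,r,\frac r2+},\qquad N^i_y=(G^{i-1},G^i)_{y,r+,\frac r2+}.$$
We have $J^i_{y,+}=G^{i-1}_{y,r}N^i_y$ and $[G^{i-1}_{y,0+},J^i_y]\subset J^i_{y,+}$. Also $J^l_y\subset G^{i-1}_{y,0+}$ for $l<i$. So $J_y=J_y^1\cdots J_y^d$ is a group, with normal subgroup $J_{y,+}=J^1_{y,+}\cdots J^d_{y,+}$. These groups are normalized by $H_{[y]}$, the stabilizer in $H$ of the image of $y$ in the reduced building of $G$.

We recall the construction from [Yu, §§4, 11], in the form given in [Fi3, §2]. Parts (Y1) and (Y2) use neither anisotropy of $Z(H)/Z(G)$ nor any condition on $y$ (see also [KY, §7]).

**(Y1)** Let $\hat\phi_{i-1}$ be the character of $J^i_{y,+}$ that equals $\phi_{i-1}$ on $G^{i-1}_{y,r}$ and is trivial on $N^i_y$. The pairing $\hat\phi_{i-1}([\cdot,\cdot])$ makes $\mathsf V_i=J^i_y/J^i_{y,+}$ a symplectic $\mathbb F_p$-space. Yu's special isomorphism identifies $J^i_y/\ker\hat\phi_{i-1}$ with the Heisenberg group $\mathsf V_i\times\mathbb F_p$, and $H_{[y]}$ acts on it through $\mathrm{Sp}(\mathsf V_i)$.

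By its construction from root groups, this isomorphism carries $J^i_y\cap U^\pm$ into $\mathsf V_i\times\{0\}$, for $U^\pm$ as in (B4). See [Yu, Proposition 11.4] and the proof of [Fi3, Theorem 3.1].

**(Y2)** Let $\omega_i$ be the Heisenberg–Weil representation of $\mathrm{Sp}(\mathsf V_i)\ltimes(\mathsf V_i\times\mathbb F_p)$ with central character $\hat\phi_{i-1}$. It has dimension $|\mathsf V_i|^{1/2}$ and is irreducible under the Heisenberg group. Yu's representation $\kappa_y$ of $H_{[y]}J_y$ has underlying space $\omega_1\otimes\dots\otimes\omega_d$, with the following action.

* An element $j\in J^i_y$ acts by $\theta_i(j)\,\omega_i(j)$ on the $i$-th factor, and by the identity on the others.
* An element $h\in H_{[y]}$ acts by $\theta_0(h)\,\omega_1(h)\otimes\dots\otimes\omega_d(h)$.

In particular, $H_{y,0+}$ acts by the scalar $\theta_0$.

**(Y3)** Let $\mathsf H_y$ be the reductive quotient of $H$ at $y$, with group of rational points $H_{y,0}/H_{y,0+}$. The triple $(\Sigma,y,\rho)$ is an input for Yu's construction if the following conditions hold:

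1. $Z(H)/Z(G)$ is anisotropic;
2. $y$ maps to a vertex of the reduced building of $H$;
3. $\rho$ is an irreducible representation of $H_{[y]}/H_{y,0+}$ whose restriction to $\mathsf H_y$ is cuspidal.

Conditions 2 and 3 amount to saying that $\text{c-Ind}_{H_{[y]}}^H\rho$ is irreducible and supercuspidal [MP, 6.6, 6.8]. Extend $\rho$ trivially across $J_y$. The output of the construction is $\text{c-Ind}_{H_{[y]}J_y}^G(\kappa_y\otimes\rho)$. It is irreducible and supercuspidal ([Yu, Theorem 15.1], with a corrected proof in [Fi3, Theorem 3.1]).

### 2.4. Two facts about finite groups

**(Gé)** Let $\omega$ be the Heisenberg–Weil representation attached to a symplectic $\mathbb F_p$-space $\mathsf V$, and let $L\subset\mathsf V$ be totally isotropic. The stabilizer of $L$ in $\mathrm{Sp}(\mathsf V)$ acts on $\omega^{L\times\{0\}}$ through the Weil representation of $\mathrm{Sp}(L^\perp/L)$, twisted by a character of order at most $2$. See [Gé, Theorem 2.4(b)], with the misprint corrected as in [Fi3, §3].

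**(HL)** Let $\mathsf U^\pm$ be the unipotent radicals of two opposite parabolic subgroups of a finite reductive group. For every representation $W$ of that group, $e_{\mathsf U^+}:W^{\mathsf U^-}\to W^{\mathsf U^+}$ is bijective. See [HL, Theorem 2.4] or [MP, Proposition 6.1].

## 3. The local formula

Fix a smooth representation $(\pi,V)$ of $G$ and a chain $\Sigma$. For $y\in\mathcal B(H)$ and $0\le t<r_0$, define
$$V_y(t)=\{v\in V:\ H_{y,t+}\text{ acts on $v$ by }\theta_0,\text{ and } N^i_y\text{ acts on $v$ by }\theta_i\text{ for }1\le i\le d\}.$$
The characters $\theta_i$ do not depend on $y$, so $\pi(h)V_y(t)=V_{hy}(t)$ for $h\in H$. Put
$$W_y=\operatorname{Hom}_{J_y}(\kappa_y,V).$$
The group $H_{[y]}J_y$ acts on $W_y$ by $g\cdot f=\pi(g)f\kappa_y(g)^{-1}$, and $J_y$ acts trivially.

Let $\mathcal A(S)$ be an apartment of $\mathcal B(H)$ containing $y$. Let $\lambda\in X_*(S)\otimes\mathbb R$, and let $M$ and $U^\pm$ be as in (B4). Write $\kappa_y^\pm\subset\kappa_y$ for the subspace fixed by all the groups $J^i_y\cap U^\pm$.

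**Lemma 2.**

(a) *The spaces $\kappa_y^\pm$ are nonzero, and $\prod_ie_{J^i_y\cap U^+}$ maps $\kappa_y^-$ injectively into $\kappa_y^+$.*

(b) *The group $H_{y,0}\cap U^\pm$ acts trivially on $\kappa_y^\pm$.*

*Proof.* Each $\theta_i$ is trivial on $G^i\cap U^\pm$. By (Y2) we may therefore treat one factor $\omega_i$ at a time.

By (B4) we have $\mathsf V_i=L^-\oplus L^0\oplus L^+$, where the summands are the images of the intersections of $J^i_y$ with $U^-$, $M$ and $U^+$. A commutator of $J^i_y\cap U^\pm$ with $J^i_y\cap MU^\pm$ lies in $J^i_{y,+}\cap U^\pm$. By (Y1), $\hat\phi_{i-1}$ is trivial there. So $L^\pm$ is orthogonal to $L^\pm\oplus L^0$. Nondegeneracy now shows that $L^+$ and $L^-$ are in duality and that $(L^\pm)^\perp=L^\pm\oplus L^0$.

(a) By this duality, $L^+$ permutes the eigenspaces of $L^-$ in $\omega_i$ simply transitively, and every character of $L^-$ occurs. Thus $\omega_i^{L^-}\ne0$, and likewise $\omega_i^{L^+}\neq0$. If $0\ne v\in\omega_i^{L^-}$, the vectors $\omega_i(l)v$ for $l\in L^+$ lie in distinct eigenspaces. Their sum is therefore nonzero.

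(b) Let $u\in H_{y,0}\cap U^\pm$. Then $u$ normalizes $J^i_y\cap U^\pm$, and its commutators with $J^i_y\cap M$ lie in $J^i_y\cap U^\pm$. So $u$ preserves $L^\pm$ and acts trivially on $(L^\pm)^\perp/L^\pm$. By (Gé), it acts on $\omega_i^{L^\pm}$ by a sign. The sign is $+1$, because $u$ lies in a pro-$p$ group and $p$ is odd. ∎

**Lemma 3 (local formula).** *Evaluation embeds $\kappa_y\otimes W_y$ in $V$, equivariantly for $H_{[y]}J_y$. For $0\le t<r_0$ we have:*

(a) $V_y(t)=\kappa_y\otimes W_y^{H_{y,t+}}$;

(b) $V_z(t)=\kappa_y^\pm\otimes W_y^{H_{z,t+}}$ *for $z=y\pm\epsilon\lambda$ and all small $\epsilon>0$.*

*Proof.* By (Y2), the restriction $\kappa_y|_{J_y}$ is irreducible, and $J_{y,+}$ acts on it by a character $\chi$. Moreover
$$[J_y:J_{y,+}]\le\prod_i|\mathsf V_i|=(\dim\kappa_y)^2 .$$
By Frobenius reciprocity, $\operatorname{Ind}_{J_{y,+}}^{J_y}\chi$ contains $\kappa_y$ with multiplicity $\dim\kappa_y$, so it contains nothing else. Hence the $\chi$-eigenspace of $J_{y,+}$ in $V$ is the $\kappa_y|_{J_y}$-isotypic subspace. Evaluation identifies this subspace with $\kappa_y\otimes W_y$.

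(a) On $J^i_{y,+}=G^{i-1}_{y,r_{i-1}}N^i_y$, the character $\chi$ equals $\theta_{i-1}$ on the first factor and $\theta_i$ on the second. The first factor lies in $N^{i-1}_y$ if $i>1$, and in $H_{y,t+}$ if $i=1$. So $V_y(t)$ is the part of the $\chi$-eigenspace on which $H_{y,t+}$ acts by $\theta_0$. Since $H_{y,t+}$ acts on $\kappa_y$ by $\theta_0$, this proves (a).

(b) By (1),
$$N^i_z=N^i_y\,(J^i_y\cap U^\pm),\qquad H_{z,t+}=H_{y,t+}\,(H_{y,t}\cap U^\pm).$$
The relevant characters $\theta_i$ are trivial on the second factors. So $V_z(t)$ is the subspace of $V_y(t)$ fixed by all the $J^i_y\cap U^\pm$ and by $H_{y,t}\cap U^\pm$. By (a), the first condition cuts out $\kappa_y^\pm\otimes W_y^{H_{y,t+}}$. By Lemma 2(b), the second then cuts out $\kappa_y^\pm\otimes W_y^{H_{z,t+}}$. ∎

## 4. Two lemmas on characters of positive depth

In this section $H$ is any twisted Levi subgroup of $G$, and $t>0$. The first lemma says that a character of depth at most $t$ becomes generic, central or trivial after a small move of the point.

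**Lemma 4.** *Let $y\in\mathcal B(H)$, and let $\eta$ be a character of $H_{y,t}/H_{y,t+}$. There exist a twisted Levi subgroup $H'\subset H$ with $y\in\mathcal B(H')$, a point $x\in\mathcal B(H')$, an $H'$-invariant element $\Gamma\in\mathfrak h'^*$, and a character $\phi$ of $H'$, with the following properties.*

(a) *For every $z\in\mathcal B(H')$, we have $\Gamma\in\mathfrak h^*_{z,-t}$ and $\phi=\psi_\Gamma$ on $H'_{z,t}$.*

(b) *$\operatorname{val}\Gamma(h_\alpha)=-t$ for every root $\alpha$ of $H$ that is not a root of $H'$.*

(c) *If $\Gamma\ne0$, then $\phi$ has depth $t$ at every point of $\mathcal B(H')$, and $t$ lies in the value group of the splitting field of $H'/H'_{\rm der}$.*

(d) *$\eta=\psi_\Gamma$ on $H_{z,t}$ for $z=y+\epsilon(x-y)$ and all small $\epsilon>0$.*

*Proof.* Write $\eta=\psi_X$ with $X\in\mathfrak h^*_{y,-t}$.

*Step 1: a torus.* Over $\bar k$, take a maximal torus $T_0$ of $H$. Consider the elements $X_0\in\mathfrak t_0^*$ with $X_0(h_\alpha)\ne0$ for all roots $\alpha$. They exist because $d\alpha(h_\alpha)=2\neq0$. For such an $X_0$, the map $Y\mapsto X_0([Y,\cdot])$ has kernel $\mathfrak t_0$, and its image is the annihilator of $\mathfrak t_0$. Hence the stabilizer of $X_0$ is smooth with identity component $T_0$, and the conjugates of such elements contain a dense Zariski-open subset of $\mathfrak h^*$.

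The coset $X+\mathfrak h^*_{y,(-t)+}$ is Zariski dense, so we may take $X$ in this open subset. The identity component $T$ of its stabilizer is then a maximal $k$-torus, and $X\in\mathfrak t^*$. By (T), it splits over a tame Galois extension $E$.

Let $R$ be the unipotent radical of any Borel subgroup of $H_E$ containing $T$, and let $\mathfrak r$ be its Lie algebra. By the Iwasawa decomposition, $y=nx_0$ with $n\in R(E)$ and $x_0\in\mathcal A(T,E)$. For $Y\in\mathfrak t(E)_0$, the element $\operatorname{Ad}(n)Y$ lies in both $Y+\mathfrak r$ and $\mathfrak h(E)_{y,0}$. Therefore
$$\operatorname{val}X(Y)=\operatorname{val}X(\operatorname{Ad}(n)Y)\ge-t.$$
Via $\mu\mapsto X(d\mu(1))$, we may thus view $X$ as a Galois-equivariant homomorphism from $X_*(T)$ to $E_{\geq-t}=\{c\in E:\operatorname{val}c\ge-t\}$.

*Step 2: $H'$, $\Gamma$ and $\phi$.* Let $\bar X$ be the reduction of $X$, with values in the $\mathbb F_p$-vector space $E_{\ge-t}/E_{>-t}$. Put
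$$\Phi'=\{\alpha\in\Phi(H,T):\bar X(\alpha^\vee)=0\},\qquad \Lambda=X_*(T)\cap\mathbb Q\Phi'^\vee .$$
By Lemma 1, the index $[\Lambda:\mathbb Z\Phi'^\vee]$ is prime to $p$, so $\bar X$ kills $\Lambda$. Hence $\Phi'$ contains every root of $H$ in its $\mathbb Q$-span. It is also Galois stable, so it is the root system of a twisted Levi subgroup $H'\supset T$ of $H$.

The torus $D=H'/H'_{\rm der}$ has cocharacter lattice $X_*(T)/\Lambda$. Lift $\bar X$ to a homomorphism $\Gamma_0:X_*(D)\to E_{\ge-t}$, taking $\Gamma_0=0$ if $\bar X=0$. Since $E/k$ is tame, some integer $c$ of $E$ has trace $1$. Then
$$\Gamma=\sum_{\sigma\in\operatorname{Gal}(E/k)}\sigma(c)\,\sigma\Gamma_0\sigma^{-1}$$
is a Galois-equivariant lift of $\bar X$, that is, an element of $\mathfrak d^*_{-t}$. Pull it back to an $H'$-invariant element of $\mathfrak h'^*$. It satisfies (b), and
$$X-\Gamma\in\mathfrak t^*_{(-t)+}.\tag{2}$$

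Extend the character $\psi_\Gamma$ of $D_t$ to the abelian group $D$, and let $\phi$ be its pullback to $H'$. Then (a) holds by (B2) and (B3). If $\Gamma\neq0$, some value of $\Gamma$ on $X_*(D)$ has valuation exactly $-t$. By equivariance, this value lies in the splitting field of $D$. Since $X_*(T')\to X_*(D)$ is surjective for every maximal torus $T'$ of $H'$, we obtain (c).

*Step 3: $y\in\mathcal B(H')$.* Now choose the Borel subgroup of Step 1 so that $H'_E$ is a standard Levi subgroup. Fix a Chevalley system $(u_\alpha)$ with root vectors $Y_\alpha$, and the corresponding origin of $\mathcal A(T,E)$. Then $Y_\alpha$ has depth $\alpha(x_0)$ at a point $x_0$, and $u_\alpha(c)$ fixes $x_0$ if $\operatorname{val}c+\alpha(x_0)\ge0$.

List the positive roots outside $\Phi'$ by increasing height as $\alpha_1,\dots,\alpha_m$. Write $y=nx_0$ with $x_0\in\mathcal A(T,E)$ and
$$n=n'u,\qquad n'\in(R\cap H')(E),\qquad u=u_{\alpha_m}(c_m)\cdots u_{\alpha_j}(c_j),$$
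where $j\leq m+1$ is as large as possible.

Suppose that $j\le m$, and put $\alpha=\alpha_j$. Comparing heights gives
$$\operatorname{Ad}(u)Y_{-\alpha}\in Y_{-\alpha}\pm c_jh_\alpha+\mathfrak r .$$
The element $n'$ preserves $\mathfrak h'^\perp(E)$, which contains $Y_{-\alpha}$. It also preserves the coset $c_jh_\alpha+\mathfrak r$. As $X$ kills both $\mathfrak h'^\perp(E)$ and $\mathfrak r$, we get
$$X(\operatorname{Ad}(n)Y_{-\alpha})=\pm c_jX(h_\alpha).$$
The right side has valuation $\operatorname{val}c_j-t$. The left side has valuation at least $-t-\alpha(x_0)$, because $\operatorname{Ad}(n)Y_{-\alpha}$ has depth $-\alpha(x_0)$ at $y$. So $u_\alpha(c_j)$ fixes $x_0$ and can be dropped, contradicting the choice of $j$. Hence $y=n'x_0\in\mathcal B(H',E)$. Since $y$ is Galois fixed, it lies in $\mathcal B(H')$.

*Step 4: the direction.* Choose $x\in\mathcal A(T,E)\cap\mathcal B(H')$. The element $X-\Gamma$ has depth greater than $-t$ at $x$, by (2). It has depth at least $-t$ at $y$, by (a) and Step 3. On an apartment, the depth of a fixed nonzero element is a minimum of affine functions, hence concave. So $X-\Gamma\in\mathfrak h^*_{z,(-t)+}$ for $z=y+\epsilon(x-y)$ and $0<\epsilon\le1$. For small $\epsilon$ we have $H_{z,t}\subset H_{y,t}$, and on this subgroup $\eta=\psi_X=\psi_\Gamma$. ∎

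**Lemma 5.** *Let $H'$ and $\Gamma$ be as in Lemma 4, and let $z\in\mathcal B(H')$. Let $W$ be a nonzero representation of $H_{z,0+}$ on which $H_{z,t}$ acts by $\psi_\Gamma$. Then $W$ has a nonzero vector fixed by $(H',H)_{z,t+,\frac t2+}$.*

*Proof.* Put $Q_a=(H',H)_{z,t+,a}$. The group $Q_t$ acts trivially, because $\Gamma$ kills $\mathfrak h'^\perp$. The filtration $Q_a$ has finitely many jumps with $t/2<a<t$. So it suffices to show, for such $a$, that $W^{Q_{a+}}\ne0$ implies $W^{Q_a}\neq0$.

Choose an eigenvector $w\in W^{Q_{a+}}$ for the abelian group $Q_a/Q_{a+}\cong\mathfrak h'^\perp_{z,a}/\mathfrak h'^\perp_{z,a+}$, with character $\xi$. Let $q\in Q_a$ and $g\in H_{z,t-a}$ correspond under (B3) to $Y_q$ and $Y_g$. The commutator $q^{-1}g^{-1}qg$ lies in $H_{z,t}$, so
$$q\,gw=gq\,(q^{-1}g^{-1}qg)\,w=\xi(q)\,\psi\big(\Gamma([Y_q,Y_g])\big)\,gw .$$

Take a maximal $k$-torus of $H'$ whose apartment over $E$ contains $z$. For roots $\alpha,\beta$ outside $H'$, the value $\Gamma([Y_\alpha,Y_\beta])$ vanishes unless $\beta=-\alpha$. In that case it has valuation $-t$, by Lemma 4(b). So $Y\mapsto\Gamma([\cdot,Y])$ is an isomorphism from $\mathfrak h'^\perp$ to its dual that lowers depth at $z$ by exactly $t$. This holds over $E$, and hence over $k$.

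We can therefore choose $Y_g\in\mathfrak h'^\perp_{z,t-a}$ with $\psi(\Gamma([\cdot,Y_g]))=\xi^{-1}$. Then $Q_a$ fixes $gw$. ∎

## 5. Lowering the depth to zero

**Proposition 6.** *For every nonzero smooth representation $V$ of $G$, there are a chain $\Sigma$ and a point $y\in\mathcal B(H)$ with $V_y(0)\ne0$.*

*Proof.* Say that a chain $\Sigma$ *occurs* if $V_y(t)\ne0$ for some $y$ and some $t\in[0,r_0)$. Let $t(\Sigma)$ be the infimum of these $t$. The chain with $d=0$ and $\phi_0=1$ occurs, because $V$ is smooth.

*The infimum is attained.* Take $y_n$ and $t_n\to t=t(\Sigma)$ with $V_{y_n}(t_n)\ne0$. After translating by elements of $H$, we may assume that the $y_n$ lie in a compact subset of one apartment. Passing to a subsequence, we may assume that $y_n\to y$. The groups defining $V_y(t)$ are given by strict inequalities on affine roots. So for large $n$ we have $N^i_y\subset N^i_{y_n}$ and $H_{y,t+}\subset H_{y_n,t_n+}$. Hence $V_y(t)\supset V_{y_n}(t_n)\neq0$.

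*Refining the chain.* Suppose that $t=t(\Sigma)>0$ and $V_y(t)\ne0$. By Lemma 3(a), there is a nonzero $w\in W_y$ on which $H_{y,t}$ acts through a character $\eta$ of $H_{y,t}/H_{y,t+}$. Apply Lemma 4 to $\eta$, and put $z=y+\epsilon(x-y)\in\mathcal B(H')$ with $\epsilon>0$ small.

The group $H_{z,t}$ acts on $w$ by $\psi_\Gamma$. In particular $H_{z,t+}$ fixes $w$. Lemmas 2(a) and 3(b), with $\lambda=x-y$, give
$$0\ne\kappa_y^+\otimes w\subset V_z(t).$$
Since $H_{z,t}\subset H_{y,0+}$, the group $H_{z,t}$ acts on this subspace by $\theta_0\psi_\Gamma$.

The $\theta_0\psi_\Gamma$-eigenspace of $H_{z,t}$ in $V_z(t)$ is therefore nonzero, and it is stable under $H_{z,0+}$. Apply Lemma 5 to its twist by $\theta_0^{-1}$. We obtain a nonzero $v\in V_z(t)$ on which
$$H'_{z,t}\text{ acts by }\theta_0\phi,\qquad (H',H)_{z,t+,\frac t2+}\text{ acts by }\theta_0.\tag{3}$$
Choose $t'\in[0,t)$ with $H'_{z,t'+}=H'_{z,t}$. If $\Gamma=0$, then $H'=H$ by Lemma 4(b), and $\phi$ is trivial on $H_{z,t}$. Then $v\in V_z(t')$, contradicting the minimality of $t$. So $\Gamma\ne0$. Define a new chain $\Sigma'$ as follows.

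* If $H'\ne H$, put $(H',t,\phi)$ at the bottom of $\Sigma$. This is a chain, because $t<r_0$ and $\phi$ is $H$-generic of depth $t$.
* If $H'=H$, replace $\phi_0$ by $\phi_0\phi$. When $r_0<\infty$, this does not change $\phi_0$ in depth $r_0$, so we still have a chain. When $r_0=\infty$, also replace $r_0$ by $t$.

In both cases, (3) says that $v$ lies in the space $V_z(t')$ attached to $\Sigma'$. So $\Sigma'$ occurs and $t(\Sigma')<t(\Sigma)$.

*Termination.* Repeat this step as long as $t(\Sigma)>0$. If the process never stopped, then $H$ would eventually be constant, since its dimension can drop only finitely often. From then on, by Lemma 4(c), the numbers $t(\Sigma)$ would form a strictly decreasing positive sequence in a fixed discrete subgroup of $\mathbb R$. This is impossible. So we reach a chain with $t(\Sigma)=0$, and this infimum is attained. ∎

## 6. Supercuspidal representations

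Now let $V$ be irreducible and supercuspidal. Choose $\Sigma$ and $y$ as in Proposition 6, and an apartment $\mathcal A(S)$ of $\mathcal B(H)$ containing $y$.

For $x\in\mathcal A(S)$, put $\mathsf W_x=W_x^{H_{x,0+}}$. This is a representation of the finite reductive group $\mathsf H_x$. The torus $S$ gives a maximal split torus of $\mathsf H_x$ with the same cocharacter lattice. For $\lambda\in X_*(S)$, let $\mathsf U_x^\pm$ be the images of $H_{x,0}\cap U^\pm$ in $\mathsf H_x$. They are the unipotent radicals of the opposite parabolic subgroups of $\mathsf H_x$ defined by $\lambda$. By (1), the case $t=0$ of Lemma 3(b) reads
$$V_{x\pm\epsilon\lambda}(0)=\kappa_x^\pm\otimes\mathsf W_x^{\mathsf U_x^\pm}\qquad\text{for small }\epsilon>0.\tag{4}$$

**Proposition 7.** *If $\lambda\in X_*(S)$ is not central in $G$, then $\mathsf W_y^{\mathsf U_y^+}=0$.*

*Proof.* Consider the ray $y+\tau\lambda$ for $\tau\geq0$. The groups defining $V_{y+\tau\lambda}(0)$ change only when an affine root crosses one of finitely many values. So there are $0=\tau_0<\tau_1<\cdots$, tending to infinity, such that $V_{y+\tau\lambda}(0)$ is a fixed space $\mathcal V_n$ for $\tau_n<\tau<\tau_{n+1}$.

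For $n\geq1$, put $x=y+\tau_n\lambda$ and
$$U_n=(H_{x,0}\cap U^+)(J^1_x\cap U^+)\cdots(J^d_x\cap U^+).$$
Each factor normalizes the later ones. So $U_n$ is a compact open subgroup of $U^+$, and $e_{U_n}$ is the product of the averaging operators of the factors. The groups $U_n$ increase with $n$ and exhaust $U^+$, because $\lambda$ is positive on all roots of $U^+$.

By (4),
$$\mathcal V_{n-1}=\kappa_x^-\otimes\mathsf W_x^{\mathsf U_x^-},\qquad\mathcal V_n=\kappa_x^+\otimes\mathsf W_x^{\mathsf U_x^+}.$$
The operators $e_{J^i_x\cap U^+}$ act only on the first tensor factor. By Lemma 2(a), their product maps $\kappa_x^-$ injectively into $\kappa_x^+$. By Lemma 2(b), the remaining operator $e_{H_{x,0}\cap U^+}$ acts on $\kappa_x^+\otimes\mathsf W_x$ as $1\otimes e_{\mathsf U_x^+}$. By (HL), $e_{\mathsf U_x^+}$ is injective on $\mathsf W_x^{\mathsf U_x^-}$. Thus $e_{U_n}$ maps $\mathcal V_{n-1}$ injectively into $\mathcal V_n$.

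It follows that $e_{U_n}=e_{U_n}\cdots e_{U_1}$ is injective on $\mathcal V_0$ for every $n$. On the other hand, $U^+$ is the unipotent radical of a proper parabolic subgroup of $G$, so the Jacquet module $V_{U^+}$ vanishes. Every vector of $V$ is therefore killed by $e_{U_n}$ for large $n$. Hence
$$0=\mathcal V_0=\kappa_y^+\otimes\mathsf W_y^{\mathsf U_y^+}.$$
Since $\kappa_y^+\ne0$, the proposition follows. ∎

**Proof of the Theorem.** We have $\kappa_y\otimes\mathsf W_y=V_y(0)\ne0$. So $\mathsf W_y$ is nonzero, and it is finite-dimensional by admissibility. Let $\rho$ be an irreducible $H_{[y]}$-subrepresentation of $\mathsf W_y$. We check the three conditions of (Y3).

Suppose that $\lambda\in X_*(S)$ is central in $\mathsf H_y$. Then $\mathsf U_y^+=1$, so $\mathsf W_y^{\mathsf U_y^+}\ne0$. By Proposition 7, $\lambda$ is central in $G$. This applies in particular to every $k$-rational cocharacter of $Z(H)$, so $Z(H)/Z(G)$ is anisotropic.

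The cocharacters of $S$ that are central in $\mathsf H_y$ span the direction of the facet of $y$ in $\mathcal A(S)$. They are all central in $G$, so $y$ maps to a vertex of the reduced building of $H$.

Every proper parabolic subgroup of $\mathsf H_y$ is conjugate to one defined by some $\lambda\in X_*(S)$, and such a $\lambda$ is not central in $G$. By Proposition 7, $\mathsf W_y$ is cuspidal. Hence so is $\rho|_{\mathsf H_y}$.

Thus $(\Sigma,y,\rho)$ is an input for Yu's construction. By Lemma 3, the representation $\kappa_y\otimes\rho$ of $H_{[y]}J_y$ embeds in $V$. Frobenius reciprocity gives a nonzero map
$$\text{c-Ind}_{H_{[y]}J_y}^G(\kappa_y\otimes\rho)\longrightarrow V.$$
Both sides are irreducible, so this map is an isomorphism. ∎

## References

[Ad] J. D. Adler, *Refined anisotropic K-types and supercuspidal representations*, Pacific J. Math. 185 (1998), 1–32.

[AR] J. D. Adler and A. Roche, *An intertwining result for p-adic groups*, Canad. J. Math. 52 (2000), 449–467.

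[BK] C. J. Bushnell and P. C. Kutzko, *The admissible dual of GL(N) via compact open subgroups*, Ann. of Math. Studies 129, 1993.

[BT] F. Bruhat and J. Tits, *Groupes réductifs sur un corps local I, II*, Publ. Math. IHÉS 41 (1972), 5–251, and 60 (1984).

[DF] J.-F. Dat and J. Fintzen, *Parametrization and reduction to depth zero of $\overline{\mathbb Z}[1/p]$-blocks of tame p-adic groups*, arXiv:2602.12333.

[Fi1] J. Fintzen, *Types for tame p-adic groups*, Ann. of Math. 193 (2021), 303–346.

[Fi2] J. Fintzen, *Tame tori in p-adic groups and good semisimple elements*, Int. Math. Res. Not. (2021); arXiv:1801.04955.

[Fi3] J. Fintzen, *On the construction of tame supercuspidal representations*, Compos. Math. 157 (2021); arXiv:1908.09819.

[Gé] P. Gérardin, *Weil representations associated to finite fields*, J. Algebra 46 (1977), 54–101.

[HL] R. B. Howlett and G. I. Lehrer, *On Harish-Chandra induction and restriction for modules of Levi subgroups*, J. Algebra 165 (1994), 172–183.

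[HM] R. Howe and A. Moy, *Hecke algebra isomorphisms for $\mathrm{GL}_n$ over a p-adic field*, J. Algebra 131 (1990), 388–424.

[Ki] J.-L. Kim, *Supercuspidal representations: an exhaustion theorem*, J. Amer. Math. Soc. 20 (2007), 273–320.

[KM] J.-L. Kim and F. Murnaghan, *Character expansions and unrefined minimal K-types*, Amer. J. Math. 125 (2003), 1199–1234.

[KY] J.-L. Kim and J.-K. Yu, *Construction of tame types*, in Representation Theory, Number Theory, and Invariant Theory, Progr. Math. 323, 2017, 337–357.

[MP] A. Moy and G. Prasad, *Jacquet functors and unrefined minimal K-types*, Comment. Math. Helv. 71 (1996), 98–121.

[SS] T. A. Springer and R. Steinberg, *Conjugacy classes*, in Lecture Notes in Math. 131, 1970, 167–266.

[Yu] J.-K. Yu, *Construction of tame supercuspidal representations*, J. Amer. Math. Soc. 14 (2001), 579–622.
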